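\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathcal Q}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\M}{\mathfrak M}
\newcommand{\s}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\size}{size}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem*{question}{Question}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{mainprop}{Main Proposition}
\newtheorem*{lemA}{Lemma A}
\newtheorem*{lemB}{Lemma B}
\newtheorem*{lemC}{Lemma C}

\begin{document}
\title[Polynomial modulations of Marcinkiewicz multipliers]{The Polynomial Carleson Operator for Marcinkiewicz multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

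\begin{abstract}
Lie proved that the Hilbert transform remains bounded on $L^p$, $1<p<\infty$, when it is maximally modulated by polynomial phases of bounded degree. We prove the same for every Marcinkiewicz multiplier, with $A_p$ weights. More generally, the $L^p$ bound holds for all multipliers of bounded $q$-variation on dyadic intervals if and only if $q<\min(p,2)$. It fails for Marcinkiewicz multipliers of second order.
\end{abstract}
\maketitle

\section{\bf Introduction}

Let $\Q_d$ be the space of real polynomials of degree at most $d$, and let $T_m$ be the Fourier multiplier operator on $\R$ with bounded symbol $m$. For Schwartz $f$ put
\[
C_{d,m}f(x):=\sup_{Q\in\Q_d}\big|T_m(e^{iQ}f)(x)\big|.
\]
When $T_m$ is the Hilbert transform, this is the Polynomial Carleson operator. Its boundedness on $L^p$, $1<p<\infty$, is the one-dimensional case of a conjecture of Stein and the main theorem of Lie's paper \cite{Li}. We study the following problem.

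\begin{question}
Does Lie's theorem need a Calder\'on--Zygmund kernel, or does it hold for all the multipliers of classical Littlewood--Paley theory?
\end{question}

For $1\le q<\infty$ let $\M_q$ be the class of symbols with
\[
\|m\|_{\M_q}:=\sup|m|+\sup_{k\in\mathbb Z,\,\pm}\operatorname{Var}_q\big(m;\pm[2^k,2^{k+1})\big)<\infty,
\]
where $\operatorname{Var}_q$ is the $q$-variation. Thus $\M_1$ is the Marcinkiewicz class. Write $M_rf=(M|f|^r)^{1/r}$, with $M$ the uncentered Hardy--Littlewood maximal operator.

\begin{mainthm} Let $d\ge1$.
\begin{enumerate}[(i)]
\item If $1\le q<2$, $r>q$, $1\le p<\infty$ and $w\in A_\infty$, then
\begin{equation}\label{CF}
\|C_{d,m}f\|_{L^p(w)}\lesssim_{d,p,q,r,w}\|m\|_{\M_q}\|M_rf\|_{L^p(w)}.
\end{equation}
Hence $C_{d,m}$ is bounded on $L^p(w)$ for $m\in\M_q$, $q<p<\infty$ and $w\in A_{p/q}$. In particular, for every Marcinkiewicz multiplier it is bounded on $L^p(\R)$ for all $1<p<\infty$.
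\item If $1<p<\infty$ and $q\ge\min(p,2)$, there is $m\in\M_q$ for which $C_{1,m}$ is unbounded on $L^p(\R)$.
\item There is a Marcinkiewicz multiplier $m$ of second order for which $C_{1,m}$ is unbounded on every $L^p(\R)$, $1<p<\infty$.
\end{enumerate}
\end{mainthm}

In (iii), second order means that $m$ is bounded and has uniformly bounded variation on the intervals cut out by the points $\pm2^k\pm2^l$. Such symbols are $L^p$ multipliers for all $1<p<\infty$, see \cite{SS}.

\subsection{Historical background and motivation}
The question joins two subjects.

\smallskip
\noindent\textbf{A. Maximal modulations.} Linear phases were treated by Carleson \cite{Ca}, Hunt \cite{Hu} and Sj\"olin \cite{Sj}, and phases without a linear term by Stein and Wainger \cite{SW}. After Lie's theorem, Zorin-Kranich \cite{ZK} proved Stein's conjecture in all dimensions for H\"older continuous kernels. An extension to doubling metric measure spaces is in \cite{BD}. Recently Fragkos and Krause \cite{FK1,FK2} found an approach to these theorems through Calder\'on--Zygmund methods.

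\smallskip
\noindent\textbf{B.~Rough multipliers.} A bounded convolution operator with $|K(y)|\lesssim|y|^{-1}$ and $|K'(y)|\lesssim|y|^{-2}$ has its symbol in $\M_1$, so (i) contains Lie's theorem. The class $\M_1$ is much larger. Its kernels include sums like $y^{-1}\sum_{k>0}\pm e^{i2^ky}$, which are not functions even away from the origin. The unmodulated theory for $\M_q$ is due to Coifman, Rubio de Francia and Semmes \cite{CRS}. Its weighted form is due to Kurtz \cite{Ku} for $q=1$ and to Kr\'ol \cite{Kr} for $q>1$, with the same classes $A_{p/q}$ as in (i).

\subsection{Intermediate results}
If $m$ has bounded variation on the \emph{whole line}, it is an average of translates of $\operatorname{sgn}$, up to a constant, and Lie's theorem applies. If $m$ has bounded $q$-variation on the whole line, $q<\min(p,2)$ and $d=1$, the bound follows from the variational Carleson theorem of Oberlin, Seeger, Tao, Thiele and Wright \cite{OSTTW}. These are the closest earlier results. Neither allows infinitely many jumps of size one, and as far as we know (i) is new even for $d=q=1$.

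One cannot sum the dyadic blocks by Littlewood--Paley theory, because the phase depends on $x$. Part (iii) shows that this obstacle is real.

\subsection{Ideas of the proof}
Let $m$ jump at the points of a lacunary set $A$. Then $T_m(e^{iQ}f)$ resonates with all the phases $Q(y)-ay$, $a\in A$. A single large coefficient of $f$ is therefore seen by infinitely many $Q$, and the usual count of trees breaks down. However, \emph{two} large coefficients in different dyadic blocks determine $Q$, up to few choices. So does a large $\ell^2$ sum of small coefficients. Until $Q$ is determined, at most one block matters, and we treat that block on its own. Once $Q$ is determined, high moments for a fixed phase pay for the number of choices.

Several tools are borrowed. The scheme of selecting representative phases by a Bessel inequality, replacing the function by a small one, and taking a union bound follows \cite{FK1,FK2}. Our replacement is a multi-frequency Calder\'on--Zygmund decomposition in the spirit of \cite{NOT}, combined with Zygmund's inequality as in \cite{TW,BC}. Lemma C is a lacunary form of Bourgain's chaining argument \cite{Bo}, and Lemma B uses the argument of Christ and Kiselev \cite{CK}. The sharp range of $q$ relies on the two theorems quoted in Section \ref{s:not}.

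\subsection{Structure of the paper}
Sections \ref{s:not} and \ref{s:disc} fix notation and decompose the operator. Section \ref{s:int} proves the basic orthogonality estimate. In Section \ref{s:main} we organize the phases, state the Main Proposition and deduce the Main Theorem. Section \ref{s:red} reduces the Main Proposition to two statements about a fixed phase, which are proved in Section \ref{s:props}. Remarks and an Appendix on lacunary sums close the paper.

\section{\bf Notations and quoted results}\label{s:not}

We write $e_a(x)=e^{iax}$, $\kappa_t=2^t\kappa(2^t\cdot)$ and $\langle g\rangle_{r,I}=(|I|^{-1}\int_I|g|^r)^{1/r}$. A dyadic interval $I$ has center $c(I)$ and length $2^{-t(I)}$. We call $t(I)$ its generation, and $I_t(x)$ is the interval of generation $t$ that contains $x$.

For $P\in\Q_d$ put $P_a(y)=P(y)-ay$ and
\[
\|P\|_{x,t}:=\sum_{j=1}^d2^{-jt}|P^{(j)}(x)|,\qquad\text{so that}\qquad\|P\|_{x,t+1}\le\tfrac12\|P\|_{x,t}.
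\]
This quantity changes by a bounded factor when $x$ moves by $O(2^{-t})$. Van der Corput's lemma \cite[Proposition 2.1]{SW} gives
\begin{equation}\label{vdc}
\Big|\int_Ve^{iP}\Big|\lesssim2^{-t}(1+\|P\|_{x,t})^{-1/d}\quad\text{for intervals }V\subset3I_t(x).
\end{equation}

The index $k$ ranges over a finite set $\K$ of integers that are congruent modulo $10$. No constant depends on $\K$. A \emph{lacunary sequence} is a sequence $(a_k)_{k\in\K}$ with $a_k\in[2^k,2^{k+1}]$. Relative to it we define
\[
[g]_{I,a}:=\frac1{|I|}\sup_{V\subset3I}\Big|\int_Vg\,e_{-a}\Big|,\qquad
\size(g,I):=\Big([g]_{I,0}^2+\sum_{k>t(I)}[g]_{I,a_k}^2\Big)^{1/2},
\]
where $V$ runs over intervals. A superscript $(\ell)$, as in $\size^{(\ell)}$, means that the index $k=\ell$ is left out. We allow $\ell=\infty$, and then nothing is left out.

Let $\V^\varrho g=\sup(\sum_\omega|T_{\one_\omega}g|^\varrho)^{1/\varrho}$, where the supremum is taken pointwise over finite families of disjoint bounded intervals $\omega$. Let $1<q<2$, $q<s<\infty$ and $W\in A_{s/q}$. We use the following results, whose constants are controlled by the characteristic of $W$.
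\begin{itemize}
\item (Kr\'ol \cite{Kr}; see also \cite{ALV}.) $\|T_mg\|_{L^s(W)}\lesssim\|m\|_{\M_q}\|g\|_{L^s(W)}$.
\item (Di Plinio, Do and Uraltsev \cite{DDU}, extending \cite{OSTTW}.) $\|\V^{q'}g\|_{L^s(W)}\lesssim\|g\|_{L^s(W)}$.
\end{itemize}
For $q<r<s$, the weight $W=(M_qg)^{r-s}$ lies in $A_{s/q}$ uniformly in $g$, by the Coifman--Rochberg lemma. Since $|g|^sW\le|g|^r$ and $M$ is bounded on $L^s(W)$, we get
\begin{equation}\label{bb}
\int_{\{M_rg\le1\}}\Big(\frac{M(T_mg)}{\|m\|_{\M_q}}+\V^{q'}g\Big)^s\lesssim_s\int|g|^r.
\end{equation}

\section{\bf Discretization}\label{s:disc}

An \emph{$n$-step multiplier} is a sum $m=\sum_{k\in\K}m_k$, where $m_k$ is a step function supported in $[2^k,2^{k+1}]$, with $|m_k|\le1$ and with at most $n$ jumps on $\R$. We call $m_k$ the \emph{block} $k$. Note that $\|m\|_{\M_q}\lesssim n^{1/q}$.

Let $A_k=\{a_k^1,\dots,a_k^n\}\subset[2^k,2^{k+1}]$ contain the jumps of $m_k$. Fix a smooth $\varpi$ supported in $[\frac14,8]$ and equal to $1$ on $[\frac12,4]$. Then $m_k$ is a linear combination, with coefficients at most $1$, of the functions $\operatorname{sgn}(\xi-a_k^i)\varpi(2^{-k}\xi)$. By differentiating these in $\xi$ one finds that the kernel of $T_m$ is a sum of $n$ \emph{elementary kernels}
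\[
K=\sum_kK_k,\qquad K_k(u)=c_k\frac{e^{ia_ku}-\gamma(2^ku)}u,\qquad|c_k|\le1.
\]
Here $(a_k)$ is lacunary and $\gamma$ is a fixed Schwartz function with $\gamma(0)=1$. For a step multiplier, $\size$ denotes the maximum of the sizes for its $n$ sequences.

Fix an even $\chi\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$, and let $\chi^\circ=\chi-\chi(2\cdot)$. For the kernel $K_k$ of a block, elementary or step, let $T_k$, $S_{t,k}$ and $D_{t,k}[\psi]$ be convolution with
\[
K_k(u),\qquad K_k(u)\chi(2^tu),\qquad K_k(u)\chi^\circ(2^tu)\psi(2^tu).
\]
Put $D_{t,k}=D_{t,k}[1]=S_{t,k}-S_{t+1,k}$. Dropping the index $k$ means summing over it. Let $H$ and $H_t$ be convolution with $\mathrm{p.v.}\,1/u$ and with $\chi^\circ(2^tu)/u$. The functions $\psi$ account for changes of phase:
\begin{equation}\label{shape}
D_{t,k}(e^{iP}g)(x)=e^{iP(x)}D_{t,k}[e^{ip}]g(x),\qquad p(u)=P(x-2^{-t}u)-P(x).
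\end{equation}
Our estimates for a single $\psi$ involve a fixed number $N_0$ of its derivatives. We write $\|\psi\|$ for its norm in $C^{N_0+2}[-2,2]$.

\smallskip
\noindent\textbf{Elementary kernels.} Put $\kappa(u)=\chi^\circ(u)\psi(u)/u$. The kernel of $D_{t,k}[\psi]$ equals
\begin{equation}\label{ker}
\one_{k>t}\,c_ke_{a_k}\kappa_t+2^{-|k-t|}(R^{t,k})_t,
\end{equation}
where $R^{t,k}$ is supported in $[-1,1]$ and $\|R^{t,k}\|_{C^j}\lesssim_j\|\psi\|_{C^j}$. Integration by parts gives, with $I=I_t(x)$,
\begin{equation}\label{pw}
|D_{t,k}[\psi]g(x)|\lesssim\|\psi\|\big(\one_{k>t}[g]_{I,a_k}+2^{-|k-t|}[g]_{I,0}\big).
\end{equation}

Fix a Schwartz function $\theta$ with $\hat\theta=1$ on $[-\frac18,\frac18]$ and $\hat\theta=0$ outside $[-\frac14,\frac14]$. Taking Fourier transforms shows that $(1-\chi(u))/u=H\theta(u)+\nu(u)$ with $\nu$ Schwartz. Put $G_k=c_ke_{-a_k}T_{\varpi(2^{-k}\cdot)}g$. For $k>t$ we have
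\begin{equation}\label{vec}
\begin{aligned}
D_{t,k}[\psi]g&=e_{a_k}\,\kappa_t*G_k+O(2^{t-k}\|\psi\|Mg),\\
S_{t,k}g&=T_kg-e_{a_k}(\theta_t*HG_k+\nu_t*G_k)+O(2^{t-k}Mg).
\end{aligned}
\end{equation}
Indeed, $\gamma$, $\hat\kappa$, $\hat\theta$ and $\hat\nu$ are Schwartz, and $1-\varpi(2^{-k}\xi)$ vanishes for $|\xi-a_k|\le2^{k-1}$.

\smallskip
\noindent\textbf{Both kinds of kernels.} We have $|K_k|\lesssim2^k$, and the blocks are separated in frequency. Hence
\begin{equation}\label{low}
|S_{t,k}g(x)|+|D_{t,k}g(x)|\lesssim2^{k-t}\langle g\rangle_{1,3I_t(x)},\qquad
\sup_j\Big|\sum_{k>j}T_kg\Big|\lesssim M\Big(\sum_kT_kg\Big).
\end{equation}

\smallskip
\noindent\textbf{Step multipliers.} The symbol of $D_{t,k}$ is bounded. Its $L^1$ norm is $O(n2^t)$, because $uK_k(u)$ is a sum of $n$ exponentials. By the Hausdorff--Young inequality,
\begin{equation}\label{hy}
|D_{t,k}g(x)|\lesssim n^{1/r}\langle g\rangle_{r,3I_t(x)},\qquad1<r<2.
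\end{equation}

\section{\bf Interactions between test functions}\label{s:int}

Fix a lacunary sequence and $0<\eta\le1$. A \emph{test function} for a pair $(I,Q)$ is a function $\varphi=\one_Ve^{iQ}U$, where $V\subset3I$ is an interval and $U$ is of one of two types:
\begin{itemize}
\item \emph{scalar}: $U=1$;
\item \emph{$\eta$-spread}: $U=\sum_{k>t(I)}b_ke_{-a_k}$, with $\|b\|_2\le1$ and $\|b\|_\infty\le\eta$.
\end{itemize}
In the second case let $U^*$ be the supremum of the moduli of the partial sums of $U$. Lemma A gives $\langle U^*\rangle_{s,7I}\lesssim_s1$.

\begin{lemma}\label{l:int}
Let $\varphi,\varphi'$ be $\eta$-spread test functions for $(I,Q)$ and $(I',Q')$, with $|I|\le|I'|$. Then
\[
\frac1{|I|}\Big|\int\varphi\overline{\varphi'}\Big|\lesssim\big(1+\|Q-Q'\|_{c(I),t(I)}\big)^{-1/d}+\eta\inf_I\big(1+(U')^*\big).
\]
For scalar test functions the same bound holds without the last term.
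\end{lemma}

\begin{proof}
The scalar case is \eqref{vdc}. Put $t=t(I)$, $P=Q-Q'$ and $\omega(\xi)=[e^{iP}]_{I,\xi}$. By \eqref{vdc},
\[
\omega(\xi)\lesssim\big(1+2^{-t}|\xi-P'(c(I))|\big)^{-1/d}.
\]
An interval of length $2^{t+j}$, $j\ge0$, contains $O(1+j)$ of the points $a_k$ with $k>t$. It contains $a_k-a_l$ for $O((1+j)^2)$ pairs of distinct $k,l>t$. Indeed, if $\max(k,l)>t+j+10$, the position of the interval determines $\max(k,l)$ up to $O(1)$ choices, and then the other index has $O(1+j)$ choices. Therefore
\begin{equation}\label{omega}
\sum_{k>t}\omega(a_k)+\sum_{k,l>t,\ k\ne l}\omega(a_k-a_l)\lesssim1.
\end{equation}

Now expand $U\overline{U'}$. The diagonal terms contribute at most $\omega(0)$, and the terms with $k\ne l$ and $l>t$ contribute $O(\eta^2)$. The part of $U'$ with $l\le t$ has derivative $O(2^t)$, so its supremum and its variation on $3I$ are $O(\inf_I(1+(U')^*))$. Integration by parts and \eqref{omega} bound its contribution by $\eta$ times this quantity.
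\end{proof}

\section{\bf The proof of the main theorem}\label{s:main}

\subsection{\bf Organizing the family of phases}
Fix an $n$-step multiplier, $1<r<2$, $w\in A_\infty$, a Schwartz function $f$ and a large integer $t_*$. Here and in Section \ref{s:red} we use only the generations $-t_*\le t<t_*$. Put
\[
E=\{M_rf\le1\},\qquad\s_j=2^{-j}(2n)^{-4}\quad(j\ge0).
\]
A \emph{forest} is a finite family $\F$ of pairs $(I,\beta)$ with $\beta\in\Q_d$, called \emph{tops}, together with a radius $\rho$. We say that $Q$ is \emph{near $\F$ at $(x,t)$} if some top satisfies $I\supset I_t(x)$ and $\|Q-\beta\|_{x,t}\le\rho$. This property persists as $t$ increases.

\begin{lemma}\label{l:forest}
There are $C_1=C_1(d,r)$ and forests $\F_j^0\subset\F_j$, $j\ge0$, with radii at most $\s_j^{-C_1}$, for which the following holds. Tops and radii increase with $j$, and from $\F_j^0$ to $\F_j$. Moreover
\begin{equation}\label{count}
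\sum_{(I,\beta)\in\F_j}w(I)\lesssim\s_j^{-C_1}w\big(\{M_rf>\s_j^{C_1}\}\big).
\end{equation}
Let $x\in E$, $t'\le t$ and $\|Q'-Q\|_{x,t}\le1$.
\begin{enumerate}[(a)]
\item If $Q$ is not near $\F_j^0$ at $(x,t)$, then $[e^{iQ'}f]_{I_{t'}(x),0}\le\s_j$.
\item Call the block $k$ \emph{$j$-marked} for $Q$ at $(x,t)$ if $Q_a$ is near $\F_j^0$ there for some $a\in A_k$. If $Q$ is not near $\F_j$ at $(x,t)$, then at most one block is $j$-marked. If $\ell$ is that block, or $\ell=\infty$ when there is none, then
\[
\size^{(\ell)}(e^{iQ'}f,I_{t'}(x))\le\s_j.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1. Selection.} Fix $0<\mu<1$ and one type of test function: scalar, or $\eta$-spread for one of the $n$ sequences. We will choose $\eta^{-1}$ and $\rho$ of size $O(\mu^{-C})$. Call $(I,Q)$ \emph{large} if $I$ meets $E$ and $|\int f\varphi|>\mu|I|$ for a test function $\varphi$ of $(I,Q)$.

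Select a large pair $(I',Q')$ with $|I'|$ maximal. Discard all pairs $(I,Q)$ with $|I|\le|I'|$, $3I\cap3I'\ne\emptyset$ and $\|Q-Q'\|_{c(I),t(I)}\le\rho$, and repeat. At any finite stage, let $\Sigma_J$ be the sum of $|I|$ over the selected pairs with $I\subset J$. Put $\mathfrak c=\sup_J\Sigma_J/|J|$, over dyadic $J$. We claim that $\mathfrak c\lesssim\mu^{-C}$.

Let $f'=f\one_{|f|\le\Lambda}$ and $1<r_1<r$. If $I$ meets $E$, then $\langle f-f'\rangle_{r_1,3I}\le\Lambda^{1-r/r_1}$. By H\"older's inequality and Lemma A, we can take $\Lambda=O(\mu^{-C})$ so that $|\int f'\varphi|>\mu|I|/2$ for every selected pair. Let $\Phi$ be the sum of the selected test functions with $I\subset J$, with suitable unimodular coefficients. Then
\[
(\mu\Sigma_J/2)^2\le3\Lambda^2|J|\,\|\Phi\|_2^2.
\]

Fix a selected $(I',Q')$. A later pair $(I,Q)$ can interact with it only if $I\subset7I'$ and $\|Q-Q'\|_{c(I),t(I)}>\rho$. By Lemma \ref{l:int} and the Carleson embedding theorem, these interactions add up to at most
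\[
C\mathfrak c\int_{7I'}\big(\rho^{-1/d}+\eta+\eta(U')^*\big)\lesssim(\rho^{-1/d}+\eta)\,\mathfrak c\,|I'|.
\]
In the scalar case the terms with $\eta$ are absent. Thus $\mathfrak c\lesssim\Lambda^2\mu^{-2}(1+(\rho^{-1/d}+\eta)\mathfrak c)$. The claim follows if we take $\rho^{-1/d}=\eta=c\mu^2\Lambda^{-2}$.

Since $f$ is integrable, only finitely many intervals occur in large pairs. So the claim shows that the selection stops. Replace each selected $(I',Q')$ by the seven tops $(I'',Q')$ with $I''\subset7I'$ and $|I''|=|I'|$, and take the radius $C\rho$. This forest has three properties.
\begin{itemize}
\item If $(I_{t'}(x),Q')$ is large, $t'\le t$ and $\|Q-Q'\|_{x,t}\le1$, then $Q$ is near it at $(x,t)$.
\item Its intervals lie in $\Omega_\mu=\{M_rf>c\mu\}$.
\item Its counting function $\mathcal N=\sum\one_I$ satisfies $\int\mathcal N^2w\lesssim\mu^{-C}w(\Omega_\mu)$.
\end{itemize}
The last one follows from the bound on $\mathfrak c$, the John--Nirenberg inequality and the reverse H\"older inequality for $w$.

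\smallskip
\textbf{Step 2. Thresholds.} Let $\mu_j=c\,\s_j^{2/(2-r)}$, and let $\eta_j$ be the corresponding $\eta$ from Step 1. Put $\delta_j=\min(\eta_j\mu_j,\s_j/2)$. Let $\F_j^0$ be the union of the scalar forests with thresholds $\delta_0,\dots,\delta_j$, and let $\rho_j$ be the largest of their radii. This gives (a), with $\delta_j$ in place of $\s_j$.

In $\F_j$ we include $\F_{j-1}$, $\F_j^0$, the $n$ spread forests with threshold $\mu_j$, and the tops of Step 3. Its radius is $17$ times the largest of the radii from Step 1 used at levels $0,\dots,j$.

\smallskip
\textbf{Step 3. Two marked blocks determine the phase.} For each ordered pair of tops $(I,\beta),(I',\beta')$ of $\F_j^0$, put $R=\beta'-\beta$. Let $J$ run over the maximal dyadic intervals in $I\cap I'$ with $|J|^2\sup_J|R''|\le2\rho_j$. Add the tops $(J,\beta_{-a})$ for all $a\in\bigcup_kA_k$ with $a/4\le R'(c(J))\le2a$. The counting function of these tops is at most $Cn$ times the square of that of $\F_j^0$. This proves \eqref{count}.

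Suppose that two blocks $k>k'$ are $j$-marked at $(x,t)$, through $a\in A_k$, $a'\in A_{k'}$ and tops $(I,\beta),(I',\beta')$. Then $\|R_{a-a'}\|_{x,t}\le2\rho_j$. So $I_t(x)$ lies in one of the intervals $J$, and
\[
|a-a'-R'(c(J))|\le4\rho_j2^t,\qquad a/2\le a-a'\le a.
\]
If $a\le16\rho_j2^t$, then $\|Q-\beta\|_{x,t}\le17\rho_j$. Otherwise $(J,\beta_{-a})$ was added, and $\|Q-\beta_{-a}\|_{x,t}\le\rho_j$. In both cases $Q$ is near $\F_j$. This is the first assertion of (b).

\smallskip
\textbf{Step 4. The size.} In the situation of (b), put $g=e^{iQ'}f$ and $I=I_{t'}(x)$. By Step 2, $[g]_{I,a}\le\delta_j$ for $a=0$ and for all $a\in A_k$ with $k\ne\ell$. Suppose that $\size^{(\ell)}(g,I)>\s_j$ for one of the sequences. By Lemma B there is $V\subset3I$ such that the vector
\[
v=\Big(|I|^{-1}\int_Vg\,e_{-a_k}\Big)_{k>t',\,k\ne\ell}
\]
has $\|v\|_2>\mu_j$. Then $b=\bar v/\|v\|_2$ has $\|b\|_\infty\le\eta_j$. So $(I,Q')$ is large for a spread forest, and $Q$ is near $\F_j$. This is a contradiction.
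\end{proof}

\subsection{\bf Main Proposition; proof of (i)}

\begin{mainprop}
Let $1<q<r<2$, $1\le p<\infty$, $w\in A_\infty$ and $\ep>0$. For every $n$-step multiplier,
\[
\|C_{d,m}f\|_{L^p(w)}\lesssim n^{1/q+\ep}\|M_rf\|_{L^p(w)}.
\]
\end{mainprop}

To deduce \eqref{CF}, let $\|m\|_{\M_q}=1$. We may assume $r<2$. By conjugation, splitting into residue classes and Fatou's lemma, we may also assume that $m$ is supported in the blocks $k\in\K$.

We use the decomposition of \cite{CRS}. Divide each block according to the integer part of $2^{iq}\operatorname{Var}_q(m;[2^k,\xi])^q$. This gives $O(2^{iq})$ intervals, on each of which $m$ oscillates by at most $2^{-i}$. Telescoping the resulting approximations gives $m=C\sum_{i\ge0}2^{-i}m^i$ almost everywhere, where $m^i$ is an $O(2^{iq})$-step multiplier. Apply the Main Proposition with an exponent $q_1\in(q,r)$. The series $\sum_i2^{-i}2^{iq(1/q_1+\ep)}$ converges for small $\ep$, which proves \eqref{CF}.

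If $w\in A_{p/q}$, then $w\in A_{p/r}$ for some $r\in(q,p)$. So $M_r$ is bounded on $L^p(w)$, and (i) is proved.

\subsection{\bf Proof of (ii) and (iii)}
For (ii), note that $q>1$. Consider the step functions $\sum_\omega c_\omega\one_\omega$ with finitely many disjoint intervals, rational data and $\sum|c_\omega|^q\le1$. Their $q$-variations are uniformly bounded. List them so that each occurs infinitely often. Place translates of them at the centers of distinct and rapidly growing dyadic intervals, and let $m\in\M_q$ be the sum.

Each of the step functions is a pointwise limit of translates of $m$. Hence $C_{1,m}f\ge\V^{q'}f$. If $q\ge2$, then $\V^{q'}\ge\V^2$, which is unbounded on $L^p$ by \cite[Section 2]{OSTTW}. If $p\le q$, take $\hat f=1$ on $[0,1]$. Intervals of length $\pi/|x|$ give $\V^{q'}f(x)\gtrsim|x|^{-1/q}$ for large $|x|$, so $\V^{q'}f\notin L^p$.

For (iii), assign distinct integers $k(\epsilon)>N+2$ to all finite sequences of signs $\epsilon=(\epsilon_1,\dots,\epsilon_N)$. Put $m=\epsilon_i$ on $2^{k(\epsilon)}+[2^i,2^{i+1})$ for $1\le i\le N$, and $m=0$ elsewhere. Let $f=\phi\sum_{i=1}^Ne_{3\cdot2^{i-1}}$, where $\phi\ne0$ is Schwartz with spectrum in $(-1,1)$. Then $\|f\|_p\lesssim\sqrt N$, whereas
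\[
C_{1,m}f\ge|\phi|\max_\epsilon\Big|\sum_{i=1}^N\epsilon_ie_{3\cdot2^{i-1}}\Big|\ge\tfrac12N|\phi|.
\]
This completes the proof of the Main Theorem.

\section{\bf Reduction of the main proposition}\label{s:red}

\subsection{\bf Two propositions for a fixed phase}

\begin{prop}[Control over a tree]\label{p:tree}
Let $K$ be elementary, or let $K(u)=1/u$ with $\K=\emptyset$. Let $g$ be bounded, $I_0$ dyadic and $\s>0$. Let $\T$ consist of the dyadic $I\subset I_0$ such that $\size(g,I')\le\s$ whenever $I\subset I'\subset I_0$. Then, for $2<s<\infty$,
\[
\int_{I_0}\sup_{t:\,I_t(x)\in\T}\Big(\Big|\sum_{t'=t(I_0)}^tD_{t'}g(x)\Big|+\sup_{\|\psi\|\le1}|D_t[\psi]g(x)|\Big)^sdx\lesssim_s\s^s|I_0|.
\]
\end{prop}

\begin{prop}[Control near a top]\label{p:top}
Fix $1<q<r<2$, $0<\ep\le\frac18$ and $C_2,N\ge1$. Let $m$ be an $n$-step multiplier and $0<\s\le(2n)^{-4}$. Let $g$ be bounded and supported in $3I_0$, with $M_rg\le1$ on a set $E$. There is $Z\subset I_0$ with $|Z|\lesssim\s^N|I_0|$ such that the following holds for $x\in(E\cap I_0)\setminus Z$, $t\ge t(I_0)$, $\|P\|_{x,t}\le\s^{-C_2}$ and every $\ell$.
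\begin{enumerate}[(a)]
\item If $\size^{(\ell)}(g,I_{t'}(x))\le\s$ for $t(I_0)\le t'\le t$, then
\[
\Big|\sum_{t'=t(I_0)}^tD^{(\ell)}_{t'}g(x)\Big|\lesssim\s^{5/8}.
\]
The same holds with $[g]_{I_{t'}(x),0}$ and $H_{t'}$ in place of the size and $D_{t'}^{(\ell)}$.
\item If $\|P\|_{x,t}\le1$, then $|D_t^{(\ell)}((e^{iP}-e^{iP(x)})g)(x)|\lesssim\s^{-3/8}\|P\|_{x,t}$.
\item If $\size^{(\ell)}(e^{iP}g,I_t(x))\le\s$, then $|D_t^{(\ell)}(e^{iP}g)(x)|\lesssim\s^{5/8}$.
\item $|S_t(e^{iP}g)(x)|+\sup_{k\in\K,\,a\in\R}|S_{t,k}(e_ae^{iP}g)(x)|\lesssim n^{1/q}\s^{-\ep}$.
\end{enumerate}
\end{prop}

\subsection{\bf Proposition \ref{p:top} implies the Main Proposition}
For each $j\ge0$ and each top $(I_0,\beta)$ of $\F_{j+1}$, apply Proposition \ref{p:top} with $\s=\s_j$, $C_2=2C_1$ and $g=e^{i\beta}f\one_{3I_0}$. Let $Z_*$ be the union of the exceptional sets. Since $w\in A_\infty$ and $N$ is arbitrary, \eqref{count} gives, for any prescribed $N'$,
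\begin{equation}\label{exc}
w(Z_*)\lesssim\sum_{j\ge0}\s_j^{N'}w\big(\{M_rf>\s_j^{C_1}\}\big).
\end{equation}
Fix $x\in E\setminus Z_*$ and $Q\in\Q_d$, and put $h=e^{iQ}f$. We shall prove that
\begin{equation}\label{goal}
\Big|\sum_{-t_*\le t<t_*}D_th(x)\Big|\lesssim n^{1/q}\s_0^{-\ep}.
\end{equation}
This suffices. Apply \eqref{exc} and \eqref{goal} to $f/\lambda$, and integrate against $\lambda^{p-1}d\lambda$ with $N'>C_1p$. The sum in \eqref{goal} tends to $T_mh(x)$ as $t_*\to\infty$. Fatou's lemma then gives the Main Proposition, with $4\ep$ in place of $\ep$.

Below, all functions are evaluated at $x$, and the first time at which an event occurs is $t_*$ if it never occurs.

\smallskip
\noindent\textbf{Step 1. One phase.} We claim that
\begin{equation}\label{one}
\Big|\sum_{t<t'}H_t(e^{iP}f)\Big|\lesssim\s_j^{1/2}\quad\text{if $P$ is not near $\F_j^0$ at $(x,t'-1)$.}
\end{equation}
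For $i\ge j$, consider the interval of times $t<t'$ at which $P$ is near $\F_{i+1}^0$ but not near $\F_i^0$. By Lemma \ref{l:forest}(a), each term in it is $O(\s_i)$, and terms that lie in no such interval vanish.

Let $(I_0,\beta)$ be a top that witnesses nearness at the start of the interval. After $O(\log(1/\s_i))$ generations we have $\|P-\beta\|_{x,t}\le\s_i$. From then on we replace $P$ by $\beta+P(x)-\beta(x)$. The total error is $O(\sum_t\|P-\beta\|_{x,t})=O(\s_i)$. Lemma \ref{l:forest}(a) applies to $Q'=\beta$ at all times up to the end of the interval. So Proposition \ref{p:top}(a), used at both ends, bounds the remaining sum by $O(\s_i^{5/8})$. Summing over $i$ proves \eqref{one}.

By \eqref{ker}, \eqref{one} and $n\le\s_j^{-1/4}$, it follows that
\begin{equation}\label{block}
\Big|\sum_{t<t'}D_{t,k}h\Big|\lesssim\s_j^{1/4},
\end{equation}
provided that at $(x,t'-1)$ the phase $Q$ is not near $\F_j$ and the block $k$ is not $j$-marked.

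\smallskip
\noindent\textbf{Step 2. All blocks but one.} Let $t_j$ be the first time at which $Q$ is near $\F_j$, so that $t_0\ge t_1\ge\cdots$. Let $\ell_j$ be the $j$-marked block at time $t_j-1$, or $\infty$ if there is none. Put
\[
Y_j=\sum_{t<t_j}D_t^{(\ell_j)}h.
\]
There are finitely many generations and blocks, so $Y_j\to0$ by \eqref{pw} and Lemma \ref{l:forest}(b). With $D_{t,\infty}=0$ we have
\[
Y_j-Y_{j+1}=\sum_{t_{j+1}\le t<t_j}D_t^{(\ell_j)}h+\sum_{t<t_{j+1}}(D_{t,\ell_{j+1}}-D_{t,\ell_j})h.
\]
The second sum vanishes if $\ell_j=\ell_{j+1}$. Otherwise, at time $t_{j+1}-1$, the block $\ell_{j+1}$ is not $j$-marked and the block $\ell_j$ is not $(j+1)$-marked. So this sum is $O(\s_j^{1/4})$ by \eqref{block}.

For the first sum, let $(I_0,\beta)\in\F_{j+1}$ witness nearness at time $t_{j+1}$, and put $P=Q-\beta$. There are $O(\log(1/\s_j))$ terms with $\|P\|_{x,t}>\s_j$, and each is $O(\s_j^{5/8})$ by Proposition \ref{p:top}(c). In the other terms we replace $e^{iP}$ by $e^{iP(x)}$. By part (b), the total error is $O(\s_j^{5/8})$. Lemma \ref{l:forest}(b) applies to $Q'=\beta$, so part (a) bounds what is left by $O(\s_j^{5/8})$. Hence $|Y_0|\lesssim\sum_j\s_j^{1/4}\lesssim1$.

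\smallskip
\noindent\textbf{Step 3. The remaining terms.} The sum in \eqref{goal} equals
\[
Y_0+\sum_{t<t_0}D_{t,\ell_0}h+(S_{t_0}-S_{t_*})h.
\]
If $t_0<t_*$, then $Q$ is near $\F_0$ from time $t_0$ on, and Proposition \ref{p:top}(d) bounds the last term.

If $\ell_0\neq\infty$, let $t'<t_0$ be the first time at which the block $\ell_0$ is $0$-marked. The terms of the middle sum with $t<t'$ are covered by \eqref{block}. The others add up to $(S_{t',\ell_0}-S_{t_0,\ell_0})h$. There are $a\in A_{\ell_0}$ and a top $(I_0,\beta)$ of $\F_0^0$ with $I_0\supset I_{t'}(x)$ and $\|Q_a-\beta\|_{x,t'}\le\s_0^{-C_1}$. So Proposition \ref{p:top}(d) applies again, with $P=Q_a-\beta$. This proves \eqref{goal}.

\section{\bf The proofs of Propositions \ref{p:tree} and \ref{p:top}}\label{s:props}

\subsection{\bf Proof of Proposition \ref{p:tree}}
For elementary $K$ and $2<s<\infty$,
\begin{equation}\label{max}
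\Big\|\sup_{t,t'}|S_tg-S_{t'}g|\Big\|_s\lesssim\|g\|_s,\qquad\Big\|\sup_t|D_t[\psi]g|\Big\|_s\lesssim\|\psi\|\,\|g\|_s.
\end{equation}
To see this, use \eqref{low} for $k\le t$ and \eqref{vec} for $k>t$. The sums $\sum_{k>t}T_kg$ are controlled by \eqref{low} and the Marcinkiewicz theorem. The other main terms are controlled by \eqref{bourgain} in Lemma C, because $G$ and $HG$ have norm $O(\|g\|_s)$ in $L^s(\ell^2)$. For $K=1/u$, \eqref{max} is classical.

By expanding a cutoff of $\psi$ in a Fourier series, it is enough to treat a single $\psi$, with $N_0$ derivatives bounded by $1$. By monotone convergence we may truncate $\T$ at some generation. We may also assume that $I_0\in\T$ and that $g$ is supported in $3I_0$.

\smallskip
\noindent\textbf{Whitney intervals.} Partition $3I_0$ into the maximal dyadic intervals $J$ such that $3J$ contains no member of $\T$. Put $g_J=g\one_J$, and write $u=t(J)$. By maximality, $J\subset3I'$ for some $I'\in\T$ with $2|J|\le|I'|\le4|J|$. Hence $\size(g_J,J)\lesssim\s$. Also
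\begin{equation}\label{van}
D_t[\psi]g_J(x)=0\quad\text{if }I_t(x)\in\T\text{ and }t\ge u,
\end{equation}
because $I_t(x)$ is then disjoint from $3J$.

\smallskip
\noindent\textbf{Molecules.} Call $F_J$ a \emph{molecule} if
\[
\langle F_J\rangle_{2s,\,J+l|J|}\lesssim\s(1+|l|)^{-3}\quad\text{for all }l\in\mathbb Z.
\]
The intervals $J$ are disjoint, so molecules satisfy $\int\sum_J|F_J||\phi|\lesssim\s\int_{3I_0}M_{(2s)'}\phi$. By duality,
\begin{equation}\label{mol}
\Big\|\sum_J|F_J|\Big\|_s\lesssim\s|I_0|^{1/s}.
\end{equation}

Call $b$ a \emph{bump} if $|b^{(j)}(x)|\lesssim2^{u(j+1)}(1+2^u|x|)^{-3}$ for $j\le2$. If $b$ and the $b^k$ are bumps, then
\begin{equation}\label{ex}
b*g_J+\sum_{k>u}(e_{a_k}b^k)*g_J
\end{equation}
is a molecule. Indeed, let $v=(b^k*(e_{-a_k}g_J))_{k>u}$. Integration by parts gives $|v|+|J||v'|\lesssim\s(1+|l|)^{-3}$ on $J+l|J|$, so Lemma A applies. The term $b*g_J$ obeys this bound pointwise.

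\smallskip
\noindent\textbf{Replacement.} Let $u'\in(u-10,u]$ lie in the residue class of $\K$, with $u'=u$ if $\K=\emptyset$. Let $\zeta\in C_c^\infty(-16,16)$ equal $1$ on $[-8,8]$, and put
\[
\pi_u(\xi)=\zeta(2^{-u'}\xi)+\sum_{k>u}\hat\theta(2^{-u}(\xi-a_k)),\qquad\tilde g_J=T_{\pi_u}g_J,\qquad\tilde g=\sum_J\tilde g_J.
\]
Each $\tilde g_J$ has the form \eqref{ex}, so $\|\tilde g\|_s\lesssim\s|I_0|^{1/s}$.

The terms of $\pi_u$ have disjoint supports, and $\pi_u=1$ within distance $c2^u$ of $0$ and of every $a_k$. Let $t<u$. Each term of \eqref{ker} has its spectrum concentrated at scale $2^t$ around a point $a\in\{0,a_k\}$, with rapid decay. Multiplying its symbol by $1-\pi_u$ therefore produces $4^{t-u}e_a$ times a bump, with the same coefficient. The at most $u-t$ terms with $t<k\le u$ may be regarded as bumps at frequency $0$. Thus
\[
2^{u-t}D_t[\psi](g_J-\tilde g_J)
\]
has the form \eqref{ex} and is a molecule.

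Now let $I_t(x)\in\T$, and let $t'$ run over $[t(I_0),t]$. By \eqref{van}, at the point $x$,
\[
\sum_{t'}D_{t'}g=\sum_{t'}D_{t'}\tilde g+\sum_J\sum_{t'<t(J)}D_{t'}(g_J-\tilde g_J)-\sum_J\sum_{t'\ge t(J)}D_{t'}\tilde g_J.
\]
Take the supremum over $t$. The first term is controlled by \eqref{max}, and the second by \eqref{mol}. In the third, the kernels are supported in $[-|J|,|J|]$. So \eqref{max}, with exponent $2s$, shows that the supremum of the inner sum is a molecule, and \eqref{mol} applies again. The same splitting, with the single term $t'=t$, treats $D_t[\psi]g$. \qed

\subsection{\bf Proof of Proposition \ref{p:top}}
Call a subset of $I_0$ \emph{negligible} if its measure is $O(\s^N|I_0|)$. Exponents denoted by $C$ do not depend on $s$ or $N$. We work on $E\cap I_0$ and use Chebyshev's inequality in the following form.

\smallskip
$(*)$ \emph{Suppose that each of at most $\s^{-C}$ functions $F$ satisfies $\int_{E\cap I_0}|F|^s\lesssim_sB^s\s^{-C}|I_0|$ for all large $s$. Then they are all at most $B\s^{-\ep/2}$ off a negligible set.}

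\smallskip
For an elementary kernel, $S_tg\to0$ as $t\to\infty$. So Proposition \ref{p:tree} and $(*)$ have this consequence. If a bounded function $h$ has $\size(h,I)\le B$ for all $I\subset I_0$ that meet $E$, then off a negligible set
\begin{equation}\label{crude}
|S_th|+\sup_{\|\psi\|\le1}|D_t[\psi]h|\lesssim B\s^{-\ep/2}\quad\text{for all }t\ge t(I_0).
\end{equation}
By Lemma B, this applies to $h=g$ with $B\approx1$. Recall that $n\le\s^{-1/4}$.

\smallskip
\noindent\textbf{Proof of (a).} The statement about $H_t$ follows from Proposition \ref{p:tree} and $(*)$. For $D_t^{(\ell)}$, fix one of the $n$ elementary kernels. Let $J$ run over the maximal dyadic intervals in $I_0$ with $\size(g,J)>2\s$.

First consider the generations before $I_{t'}(x)$ enters some $J$. Let $D_{t'}^\epsilon$ be the operator with coefficients $\epsilon_kc_k$, for independent random signs $\epsilon_k$. Then $D_{t'}^{(\ell)}=D_{t'}-\mathbb E\,\epsilon_\ell D_{t'}^\epsilon$ for $\ell\in\K$. So the partial sums are dominated, for all $\ell$ at once, by an average of the functions estimated in Proposition \ref{p:tree}.

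If $I_{t'}(x)=J$ for some $t'\le t$, the hypothesis forces $\ell$ to be the only index $k>t(J)$ with $[g]_{J,a_k}>\s$. So $\ell$ is determined by $J$. We apply Proposition \ref{p:tree} on each $J$, with this block removed. The intervals $J$ are disjoint, so $(*)$ gives the total bound $O(n\s^{1-\ep/2})$.

\smallskip
\noindent\textbf{Proof of (b).} In \eqref{shape} we have $\|e^{ip}-1\|\lesssim\|P\|_{x,t}$. Use \eqref{crude} for the sum of all blocks, and \eqref{pw} for the block $\ell$.

\smallskip
\noindent\textbf{The single block in (d).} Replace $e^{iP}$ by $e^{iP(x)}$. By \eqref{hy}, the error is at most
\[
Cn^{1/r}\sum_{t'\ge t}\min(1,\|P\|_{x,t'})\lesssim n^{1/r}\log(1/\s).
\]
The symbol of $S_{t,k}$ is an average of translates of $m_k$ against a measure of bounded mass. Hence $|S_{t,k}(e_ag)|\lesssim n^{1/q}\V^{q'}g$ for all $t,k,a$. Now use \eqref{bb} and $(*)$.

\smallskip
For the rest of (d), it suffices to show that off a negligible set
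\begin{equation}\label{dprime}
|D_t(e^{iP}g)(x)|+|S_tg(x)|\lesssim n^{1/q}\s^{-\ep/2}.
\end{equation}
Indeed, write $S_t=\sum_{t'\ge t}D_{t'}$. Apply \eqref{dprime} to the $O(\log(1/\s))$ terms with $\|P\|_{x,t'}>\s$. Apply (b), and then \eqref{dprime}, to the sum of the others. We prove (c) and \eqref{dprime} together.

\smallskip
\noindent\textbf{Step 1. Finitely many phases and a bounded function.} The polynomials $p$ in \eqref{shape} have coefficients at most $\s^{-C_2}$. Choose $\s^{-C}$ of them so that every $e^{ip}$ is within $\s^3$, in the norm $\|\cdot\|$, of one of the chosen functions. From now on $\psi=e^{ip}$ is one of these. Note that $\|\psi\|\le\s^{-C}$.

Let $g'=g\one_{|g|\le\Lambda}$ and $1<r_1<r$. On intervals that meet $E$, Lemma B gives $\size(g-g',I)\lesssim\Lambda^{1-r/r_1}$. Choose $\Lambda=\s^{-C}$ so that this is at most $\s^3/\|\psi\|$ for every chosen $\psi$.

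We replace $g$ by $g'$, and the phase by a chosen one. Consider any of the elementary kernels. Off a negligible set, \eqref{crude} and \eqref{pw} show that $D_t$, $D_t^{(\ell)}$ and $S_t$ change by $O(\s^2)$. By \eqref{pw}, the vector $(D_{t,k})_k$ changes by $O(\s^2)$ in $\ell^2$, and its part with $k\le t$ changes by $O(\s^2)$ in $\ell^1$.

\smallskip
\noindent\textbf{Step 2. The blocks $k\le t+L$.} Let $L\approx\log(1/\s)$ be an integer so large that the error terms $2^{-L}\s^{-C}$ below are at most $\s^3$. In (c), the blocks $k\le t+L$, $k\ne\ell$, contribute $O(nL\s)$, by \eqref{pw} applied to $e^{iP}g$. In \eqref{dprime} they contribute $O(L^2n^{1/r})$, by \eqref{low} and \eqref{hy}. It remains to treat the sums over $k>j$, where $j=t+L$.

\smallskip
\noindent\textbf{Step 3. Few generations.} For each elementary kernel and each chosen $\psi$, form $G$ from $g'$ as in \eqref{vec}. Apply Lemma C with $\lambda=\s^3$ to the pairs $(\kappa,G)$, $(\theta,HG)$ and $(\nu,G)$. Let $\J$ consist of $I_0$ and all the resulting intervals inside $I_0$. Since $\|G\|_2^2\le\s^{-C}|I_0|$,
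\[
\sum_{J\in\J}|J|\le\s^{-C}|I_0|.
\]
Let $J$ be the smallest member of $\J$ that contains $I_t(x)$, and let $\tau=t(J)$. We replace $t$ by $\tau$. By \eqref{vec}, Lemma C and $(*)$, off a negligible set this changes the elementary sums
\[
\sum_{k>j}D_{t,k}[\psi]g'(x),\qquad\sum_{k>j}S_{t,k}g'(x)
\]
by $O(\s^2)$. It also changes the vector $(D_{t,k}[\psi]g'(x))_{k>j}$ by $O(\s^2)$ in $\ell^2$.

Split each $J\in\J$ that meets $E$ into intervals $J'$ of generation $\tau+L$. By $(*)$, it now suffices to prove $L^s$ bounds on each $J'$, for fixed $\tau$ and $\psi$. The supremum over $j\ge\tau+L$ and over $\ell$ must be taken inside the norm.

\smallskip
\noindent\textbf{Step 4. End of the proof of (c).} Fix an elementary kernel, and put
\[
v=\big(c_k\,\kappa_\tau*(e_{-a_k}g')\big)_{k>\tau+L}.
\]
By \eqref{ker}, $D_{\tau,k}[\psi]g'=e_{a_k}v_k+O(2^{\tau-k}\s^{-C})$. We have $|J'||v'|\le\s^3$ on $J'$. By Lemma A, we may therefore replace $v$ by the constant vector $\bar v=v(c(J'))$.

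By the hypothesis of (c) and Steps 1 and 3, we need only consider the pairs $(j,\ell)$ with $\|\bar v\one_{k>j,\,k\ne\ell}\|_2\le C\s$. Let $(j_0,\ell_0)$ be such a pair with $j_0\ge\tau+L$ minimal, and put $v^\circ=\bar v\one_{k>j_0,\,k\ne\ell_0}$. For any such pair,
\[
\sum_{k>j,\ k\ne\ell}\bar v_ke_{a_k}=\sum_{k>j}v_k^\circ e_{a_k}+O(\s),
\]
because the two sums differ by at most two terms, each of size $O(\s)$. By Lemma A, the supremum of the right side has norm $O(\s|J'|^{1/s})$ in $L^s(J')$. Applying $(*)$ and summing over the $n$ kernels proves (c).

\smallskip
\noindent\textbf{Step 5. End of the proof of \eqref{dprime}.} Put $P^\circ(y)=p(2^\tau(c(J')-y))$. For $x\in J'$,
\[
D_{\tau,k}(e^{iP^\circ}g')(x)=D_{\tau,k}[\psi(\cdot+z)]g'(x),\qquad z=2^\tau(c(J')-x),\quad|z|\le2^{-L}.
\]
For an elementary kernel, the difference between this and $D_{\tau,k}[\psi]g'$ is $e_{a_k}v_k+O(2^{\tau-k}\s^{-C})$, where now $|v|+|J'||v'|\lesssim\s^3$ on $J'$. By Lemma A we may discard it.

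What remains is to bound $\sup_j|\sum_{k>j}S_{\tau,k}h|$ and $\sup_j|\sum_{k>j}D_{\tau,k}h|$ for the step multiplier, where $h$ is a fixed function with $|h|\le|g|\one_{3J}$. The truncated symbols are averages of translates of the $m_k$, against a measure of bounded mass that does not depend on $k$. By \eqref{low}, both suprema are therefore dominated by averages over $\xi$ of $M(T_m(e_\xi h))$. By \eqref{bb}, their norms in $L^s(E)$ are $O(n^{1/q}|J|^{1/s})$. There are $2^L\le\s^{-C}$ intervals $J'$ in each $J$, so $(*)$ gives \eqref{dprime}. \qed

\section{\bf Remarks}

1) Apply the Main Theorem to multipliers that equal random signs on the intervals $\Delta=\pm[2^k,2^{k+1})$. Khintchine's inequality then gives a modulation invariant Littlewood--Paley inequality with sharp cutoffs:
\[
\Big\|\sup_{Q\in\Q_d}\Big(\sum_\Delta|T_{\one_\Delta}(e^{iQ}f)|^2\Big)^{1/2}\Big\|_{L^p(w)}\lesssim\|f\|_{L^p(w)},\qquad1<p<\infty,\quad w\in A_p.
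\]

2) The counterexample in (iii) uses many translates of the singular set that share a large subset. Estimate \eqref{omega} and Step 3 of Lemma \ref{l:forest} are the two places where this is excluded for lacunary sets.

3) The theorem has no analogue for Marcinkiewicz multipliers of product type on $\R^2$. That class contains the double Hilbert transform, for which Fefferman's example \cite{Fe} already defeats linear phases.

4) We make no claim about weak type bounds at $p=q$, and we have not tracked the dependence of the constants on $p$ and $d$.

\section{\bf Appendix: lacunary sums}

Here $(a_k)$ is a lacunary sequence and $|v|$ is the $\ell^2$ norm.

\begin{lemA}
Let $I$ be an interval with $|I|\approx2^{-t}$, let $v\in C^1(I;\ell^2)$, and let $s<\infty$. Then
\[
\Big\langle\sup_{j\ge t}\Big|\sum_{k>j}v_ke_{a_k}\Big|\Big\rangle_{s,I}\lesssim_s\big\langle|v|+|I||v'|\big\rangle_{1,I}.
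\]
\end{lemA}

\begin{proof}
For constant $v$ this is Zygmund's inequality. To recall why, multiply the sum by a Schwartz function adapted to $I$, of modulus at least $1$ on $I$, with spectrum in $[-2^{t-2},2^{t-2}]$. The Littlewood--Paley inequality bounds the product in $L^s$, and its tails are dominated by its maximal function. In general, write $v(x)=v(x_0)+\int_{x_0}^xv'$, use Minkowski's inequality, and average over $x_0\in I$.
\end{proof}

\begin{lemB}
Let $1<r<2$. Then $\size(g,I)\lesssim\langle g\rangle_{r,3I}$. If $\langle g\rangle_{r,3I}\le1$ and $\K'\subset\{k>t(I)\}$, then
\[
\Big(\sum_{k\in\K'}[g]_{I,a_k}^2\Big)^{1/2}\lesssim\mu^{1-r/2},\qquad\mu:=\sup_{V\subset3I}\Big(\sum_{k\in\K'}\Big|\frac1{|I|}\int_Vg\,e_{-a_k}\Big|^2\Big)^{1/2}.
\]
\end{lemB}

\begin{proof}
Let $\langle g\rangle_{r,3I}\le1$. By repeated bisection, divide $3I$ at stage $i$ into $2^i$ intervals with equal integrals of $|g|^r$. By the dual form of Lemma A, the vector of coefficients of each of them has norm $O(\min(\mu,2^{-i/r}))$. Up to a set on which $g$ vanishes almost everywhere, any $V$ is a disjoint union of at most two intervals from each stage. So the left side is at most $C\sum_{i\ge0}2^{i/2}\min(\mu,2^{-i/r})$. This gives both assertions.
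\end{proof}

For a family $\J$ of dyadic intervals, let $\tau=\tau(x,t)$ be the largest generation $\tau\le t$ with $I_\tau(x)\in\J$. If there is none, we put $\kappa_\tau=0$.

\begin{lemC}
Let $\kappa$ be Schwartz, with a sufficiently high Schwartz norm at most $B$. Let $G\in L^2(\R;\ell^2)$ and $\lambda>0$. There is a family $\J$ with $\sum_{J\in\J}|J|\lesssim\lambda^{-2}B^2\|G\|_2^2$ such that the following holds for $\J$ and for every larger family. We have $|(\kappa_t-\kappa_\tau)*G(x)|\lesssim\lambda$, and for $2<s<\infty$,
\[
\int\sup_t\sup_{j\ge t}\Big|\sum_{k>j}e_{a_k}\,(\kappa_t-\kappa_\tau)*G_k\Big|^s\lesssim_s\lambda^{s-2}B^2\|G\|_2^2.
\]
Moreover
\begin{equation}\label{bourgain}
\Big\|\sup_t\Big|\sum_{k>t}e_{a_k}\,\kappa_t*G_k\Big|\Big\|_s\lesssim_sB\|G\|_{L^s(\ell^2)},\qquad2<s<\infty.
\end{equation}
\end{lemC}

\begin{proof}
Let $B=1$. Let $X_t$ be $\int\kappa$ times the dyadic martingale of $G$, and put $v_t=\kappa_t*G-X_t$. For $I$ of generation $t$, put $\alpha_I=\langle|v_t|+|I||v_t'|\rangle_{1,I}$, so that $|v_t|\le\alpha_I$ on $I$. The square function estimate $\sum_t\|v_t\|_2^2\lesssim\|G\|_2^2$ is in \cite[Section 3]{JSW}. Together with Plancherel's theorem for the derivatives, it gives
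\[
\sum_I\alpha_I^2|I|\lesssim\|G\|_2^2.
\]

For $i\ge0$, define a piecewise constant approximation $X_t^i$ as follows. It starts from $0$ at $t=-\infty$, and it is reset to $X_t$ whenever $X_t$ differs from its current value by more than $2^{-i}\lambda$. Let $\J_i$ be the family of intervals at which resets occur. By orthogonality of martingale increments,
\[
\sum_{J\in\J_i}|J|\lesssim4^i\lambda^{-2}\|G\|_2^2.
\]
Let $\J$ consist of $\J_0$, the intervals with $\alpha_I>\lambda$, and the children of the latter.

If $\tau<t$, then $X_t^0=X_\tau^0$, and both $I_t(x)$ and $I_\tau(x)$ have $\alpha_I\le\lambda$. This remains true for larger families, and it gives the pointwise bound. Furthermore,
\[
(\kappa_t-\kappa_\tau)*G=v_t-v_\tau+\sum_{i\ge0}\big((X_t^{i+1}-X_t^i)-(X_\tau^{i+1}-X_\tau^i)\big).
\]
If $\tau$ does not exist, the same holds with the terms at time $\tau$ equal to zero.

By Lemma A, the terms $v_t,v_\tau$ contribute at most $C\sum_{\alpha_I\le\lambda}\alpha_I^s|I|\lesssim\lambda^{s-2}\|G\|_2^2$ to the integral. The vector $X^{i+1}-X^i$ has norm at most $2^{1-i}\lambda$, and it changes only at intervals of $\J_i\cup\J_{i+1}$. Applying Lemma A on each of these, we see that the $i$-th term has $L^s$ norm at most
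\[
C\,2^{-i}\lambda\big(4^i\lambda^{-2}\|G\|_2^2\big)^{1/s}.
\]
This is summable in $i$, because $s>2$.

Finally, let $|G|\le\one_F$ and take $\lambda$ to be a large constant. Then $\J$ is empty, so the left side of \eqref{bourgain} is $O(|F|^{1/s})$. This holds for every $s>2$, and real interpolation gives \eqref{bourgain}.
\end{proof}

\end{document}
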